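\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tp}{\widetilde\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Horoballs and finite-volume quotients of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded convex domain in $\CC^n$ which has a quotient of finite volume by a discrete group of automorphisms is biholomorphic to a bounded symmetric domain. This establishes the conjectured finite-volume form of Frankel's theorem, with no further hypothesis on the boundary or on the group. More generally, if a convex domain without complex lines is not symmetric, then in each of its discrete quotients the volume of the Kobayashi ball of radius $t$ grows at least as fast as $e^{2t}$. The proof produces, for almost every extremal disc, a convex realisation of the domain in which the horoballs along that disc are translates of the domain.
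\end{abstract}

\maketitle

\section{Introduction}

A bounded symmetric domain can always be realised as a convex domain and, by a theorem of Borel \cite{bo}, it always has compact quotients. Confirming a conjecture of Yau, Frankel \cite{fr} proved the converse: a convex domain in $\CC^n$ which contains no complex line and covers a compact complex manifold is biholomorphic to a bounded symmetric domain. Many quotients arising in arithmetic and in moduli theory, however, have finite volume without being compact. It is a long-standing conjecture that the converse extends to them, that is, \emph{a bounded convex domain with a quotient of finite volume is symmetric}. We refer to \cite{lw,siu} for the background.

To our knowledge, only special cases have been established. Liu and Wu \cite{lw} obtained symmetry under additional hypotheses, which include irreducibility of the fundamental group and either smoothness of the boundary or the presence of a one-parameter group of automorphisms. Zimmer \cite{zi} showed that a bounded convex domain with $C^{1,\varepsilon}$ boundary which covers a manifold of finite volume is biholomorphic to the ball. The best-known test case, Siu's conjecture that the Teichm\"uller space of a closed surface of genus at least two has no convex realisation, was proved by Markovic \cite{ma} by methods particular to Teichm\"uller theory. The obstacle in general is that Frankel's argument rescales the domain along specially chosen sequences of points, and in a non-compact quotient these may leave every compact set.

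In this paper we prove the conjecture in full, in Corollary \ref{finite}. It is a consequence of Theorem \ref{main}, which gives symmetry as soon as the volume of the ball of radius $t$ in the quotient is $o(e^{2t})$ along some sequence $t\to\infty$. The domain may be unbounded and the group may have torsion. We deduce in Corollary \ref{qp} that a bounded convex domain which covers a quasi-projective manifold is symmetric. The theorems of Frankel and Markovic just mentioned are not used, and are recovered as special cases.

Chu and Rigby \cite{cr} construct horoballs as limits of Kobayashi balls and show that, in a bounded symmetric domain of finite rank, these are affine copies of the domain itself. A similar phenomenon appears in our proof. Their construction is carried out for convex domains in Theorem \ref{horo}. In Theorem \ref{equality} we attach to almost every cotangent vector a number $b$ with $|b|\le1$ and show that, when $b=1$, the corresponding horoballs are translates of the domain and there is a one-parameter group of automorphisms. Theorem \ref{mean} shows that $b$ is close to $1$ \emph{on average} over the cotangent vectors which point at a given set from far away. This replaces the choice of special sequences. The other ingredients are Lempert's theory of complex geodesics \cite{le}, Liouville's theorem for the geodesic flow, Frankel's affine rescaling \cite{fr,fr2} and a theorem of Hano \cite{ha} on homogeneous domains.

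We now fix the notation and recall some standard facts, for which we refer to \cite{ab,ko}. Let $V=\CC^n$, with Euclidean norm $|\cdot|$ and complex dual $V^*$. Let $\DD$ be the open unit disc and $\HH=\{\tau\in\CC:\re\tau>0\}$. The Kobayashi distance $\kappa$ is normalised by $\kappa_\DD(0,r)=\tanh^{-1}r$.

Throughout, $D\subset V$ is a convex domain which is \emph{hyperbolic}, that is, contains no complex affine line. Such a domain is biholomorphic to a bounded domain and its closed Kobayashi balls are compact \cite{ba} and convex. In particular, a sequence of holomorphic maps into $D$ which converges in $D$ at one point has a subsequence converging locally uniformly to a map into $D$. By H.~Cartan's theorem, the group $\Aut D$ of biholomorphic self-maps is a Lie group acting properly on $D$. We call $D$ \emph{symmetric} if it is biholomorphic to a bounded symmetric domain.

The Kobayashi--Royden metric of $D$ is a continuous family of norms, whose integrated distance is $\kappa$. Its closed unit ball at $z\in D$ is
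\[
I_z=\{\varphi'(0):\ \varphi:\DD\to D \text{ holomorphic},\ \varphi(0)=z\}.
\]
A \emph{covector} is a pair $x=(z,\alpha)\in D\times V^*$ with $\alpha\ne0$, and its length is
\[
\|x\|=\max\{|\alpha(u)|:u\in I_z\}.
\]
A biholomorphic map $F$ acts on covectors by $Fx=(F(z),\alpha\circ F'(z)^{-1})$. This action preserves lengths, and also the Lebesgue measure $m$ of $V\times V^*$. Let $X$ be the set of covectors of length less than $1$. The \emph{volume} of a Borel set $E\subset D$ is
\begin{equation}\label{vol}
\vol(E)=m\{(z,\alpha)\in X: z\in E\}.
\end{equation}
This is the Holmes--Thompson volume of the Kobayashi--Royden metric. It is biholomorphically invariant and decreases when the domain is enlarged. By Remark \ref{volumes} below, it may be replaced in our main results by any of the usual invariant volumes.

Finally, we recall the Julia--Wolff lemma: for each holomorphic map $f:\HH\to\HH$,
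\begin{equation}\label{jw}
c=\lim_{t\to+\infty}\frac{f(t)}{t}\ \text{ exists in } [0,\infty),\quad\text{and}\quad \re f(\tau)\ge c\re\tau\quad(\tau\in\HH).
\end{equation}

\section{Horoballs in convex domains}

The idea is easily seen in one dimension. In $\HH$, the Poincar\'e discs with centre $k$ and radius $\frac12\log(k/\lambda)$ increase, as $k\to\infty$, to the horodisc $\HH+\lambda$. Thus the horodiscs at infinity are translates of $\HH$, and multiplying the direction of translation by $i$ gives a group of automorphisms. Among convex planar domains, half-planes can be recognised from a single Taylor coefficient: by Loewner's classical inequality, a convex univalent function $\zeta+b\zeta^2+\cdots$ on $\DD$ has $|b|\le1$, and $b=1$ only for $\zeta/(1-\zeta)$. We extend the first of these facts to higher dimensions in this section, and the second in Section \ref{along}.

We need the following normalisation, which goes back to Frankel \cite{fr2}. Let
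\[
\Pi=\{w\in V:\re w_i<1 \text{ for } i=1,\dots,n\}.
\]

\begin{lem}\label{normal}
There is a constant $c_n>0$, depending only on $n$, such that for each $z\in D$ some complex affine bijection $A:V\to V$ satisfies $A(z)=0$ and
\[
\{w:|w|<c_n\}\subset A(D)\subset\Pi.
\]
\end{lem}

\begin{proof}
We may assume $z=0$. Choose $e_1,\dots,e_n$ successively, $e_i$ being a point of $\partial D$ nearest to $0$ in the complex subspace $V_i=\{e_1,\dots,e_{i-1}\}^\perp$. This is possible since $D$ contains no complex line. Take $\ell_i\in V^*$ with $\re\ell_i<1$ on $D$ and $\re\ell_i(e_i)=1$. As $D$ contains the open ball of radius $|e_i|$ in $V_i$, we have $\ell_i=\langle\cdot,e_i\rangle/|e_i|^2$ on $V_i$. As $\DD e_j\subset D$, we also have $|\ell_i(e_j)|\le1$ for all $i,j$.

Hence the matrix $(\ell_i(e_j))$ is triangular with unit diagonal and entries bounded by $1$, and its inverse is bounded in terms of $n$. By convexity, $D$ contains $\sum_jw_je_j$ whenever $\sum_j|w_j|<1$. Therefore $A=(\ell_1,\dots,\ell_n)$ has the required properties.
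\end{proof}

\begin{rem}\label{volumes}
Like \eqref{vol}, the Kobayashi--Eisenman volume, the volume of the complete K\"ahler--Einstein metric and the Bergman kernel form are invariant and decrease when the domain is enlarged. Since $\Pi$ is biholomorphic to a polydisc, Lemma \ref{normal} shows that on $D$ the ratio of any two of them is bounded by a constant depending only on $n$. The same applies to the Riemannian volume of the Bergman metric, because the product of the Bergman kernel and the Bergman metric tensor is also monotone. The phrase `finite volume' is therefore unambiguous for quotients of $D$.
\end{rem}

Let $\psi:\HH\to D$ be holomorphic and let $\lambda>0$. For integers $k>\lambda$, consider the Kobayashi balls
\[
D_k(\lambda)=\left\{w\in D:\kappa(w,\psi(k))\le\tfrac12\log(k/\lambda)\right\}.
\]
Following \cite{cr}, we define the \emph{closed horoball} along $\psi$ to be their limit
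\[
S(\psi,\lambda)=\{w\in\overline D: w=\lim_kw_k \text{ for some } w_k\in D_k(\lambda)\}.
\]
It is a closed set. It contains $\psi(\lambda)$, since $\kappa_\HH(\lambda,k)=\frac12\log(k/\lambda)$.

\begin{thm}\label{horo}
Let $\psi:\HH\to D$ be holomorphic. Then $v=\lim_{t\to+\infty}\psi(t)/t$ exists in $V$, and the following hold.
\begin{enumerate}
\item[(i)] $D+\tau v\subset D$ for $\re\tau\ge0$. In particular, $D+itv=D$ for $t\in\RR$.
\item[(ii)] $S(\psi,\lambda)\subset\overline D+\lambda v$ for all $\lambda>0$.
\item[(iii)] The affine map $\psi_0(\tau)=\psi(1)+(\tau-1)v$ sends $\HH$ into $D$.
\item[(iv)] $S(\psi_0,\lambda)=\overline D+\lambda v$ for all $\lambda>0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal L$ be the set of complex affine functions $\ell$ on $V$ with $\re\ell>0$ on $D$, and write $\ell_0$ for the linear part of $\ell$. By convexity,
\begin{equation}\label{sep}
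D=\bigcap_{\ell\in\mathcal L}\{\re\ell>0\},\qquad \overline D=\bigcap_{\ell\in\mathcal L}\{\re\ell\ge0\}.
\end{equation}
The linear parts span $V^*$, by Lemma \ref{normal}. Applying \eqref{jw} to the functions $\ell\circ\psi$, we find that $v$ exists and that $\ell_0(v)\in[0,\infty)$ for all $\ell\in\mathcal L$. Together with \eqref{sep}, this gives (i).

For (ii), let $w=\lim_kw_k$ with $w_k\in D_k(\lambda)$, and let $\ell\in\mathcal L$. We have
\[
1-\tanh^2\kappa_\HH(\sigma,\tau)=\frac{4\re\sigma\,\re\tau}{|\sigma+\overline\tau|^2}\qquad(\sigma,\tau\in\HH).
\]
Since $\ell:D\to\HH$ does not increase distances, it follows that
\[
\frac{\re\ell(w_k)\,\re\ell(\psi(k))}{|\ell(w_k)+\overline{\ell(\psi(k))}|^2}\ge\frac{k\lambda}{(k+\lambda)^2}.
\]
If $\ell_0(v)>0$, we multiply by $k$ and let $k\to\infty$ to obtain $\re\ell(w)\ge\lambda\ell_0(v)$. This inequality is trivial if $\ell_0(v)=0$. Hence $w-\lambda v\in\overline D$ by \eqref{sep}.

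Let $z=\psi(1)$. Since $z\in S(\psi,1)$, we have $z-v\in\overline D$ by (ii). For $\ell\in\mathcal L$ and $\tau\in\HH$, the number
\[
\re\ell(\psi_0(\tau))=\re\ell(z-v)+\ell_0(v)\re\tau
\]
is positive if $\ell_0(v)>0$, and equals $\re\ell(z)>0$ otherwise. This proves (iii).

For (iv), one inclusion is (ii) applied to $\psi_0$. Conversely, let $y\in D$ and choose a holomorphic map $h:\DD\to D$ with $h(0)=y$ and $h(a)=z$ for some $a\in(0,1)$. For large $k$, it follows from (i) that
\[
\tau\mapsto h\left(a\,\frac{k-1+\lambda}{k-1-\lambda}\cdot\frac{\tau-\lambda}{\tau+\lambda}\right)+\tau v
\]
maps $\HH$ into $D$. It sends $\lambda$ to $y+\lambda v$ and $k-1$ to $\psi_0(k)$, so that $\kappa(y+\lambda v,\psi_0(k))\le\frac12\log(k/\lambda)$. Hence the closed set $S(\psi_0,\lambda)$ contains $D+\lambda v$, and therefore $\overline D+\lambda v$.
\end{proof}

The theorem is of interest only when $v\ne0$, which never happens in a bounded domain. Our task is to find convex realisations of $D$ in which it does happen.

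\section{Extremal discs}

Let $x=(z,\alpha)$ be a covector. An \emph{extremal disc} for $x$ is a holomorphic map $\varphi:\DD\to D$ with $\varphi(0)=z$ and $\alpha(\varphi'(0))=\|x\|$. One always exists. We call $x$ \emph{regular} if there is only one $u\in I_z$ with $\re\alpha(u)=\|x\|$, and then denote this vector by $u(x)$.

Regularity means that the convex function $\|(z,\cdot)\|$ is real differentiable at $\alpha$. Hence the regular covectors form a Borel set whose complement is $m$-null. This set is preserved by biholomorphic maps between hyperbolic convex domains.

\begin{lem}\label{unique}
A regular covector $x$ has exactly one extremal disc.
\end{lem}

\begin{proof}
Suppose that $\varphi_0\ne\varphi_1$ are extremal discs for $x=(z,\alpha)$. Both have derivative $u=u(x)$ at $0$, so that $\varphi_0(\zeta)-\varphi_1(\zeta)=\zeta^dw+O(\zeta^{d+1})$ with $d\ge2$ and $w\ne0$. For $0<s<1$, the maps
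\[
\chi_\pm(\zeta)=\frac{\varphi_0(s\zeta)+\varphi_1(s\zeta)}2\pm\frac{\zeta^{d-1}+\zeta^{1-d}}2\cdot\frac{\varphi_0(s\zeta)-\varphi_1(s\zeta)}2
\]
are holomorphic near $\overline\DD$, with $\chi_\pm(0)=z$. For $|\zeta|=1$ we have $(\zeta^{d-1}+\zeta^{1-d})/2\in[-1,1]$ and hence $\chi_\pm(\zeta)\in D$. By \eqref{sep} and the minimum principle, $\chi_\pm(\DD)\subset D$. Thus $su\pm s^dw/4\in I_z$, and letting $s\to1$ gives $u\pm w/4\in I_z$. Both of these vectors must maximise $\re\alpha$ on $I_z$, which contradicts regularity.
\end{proof}

We denote this disc by $\varphi_x$. By uniqueness and normality, it depends continuously on the regular covector $x$. For a biholomorphic map $F$ between hyperbolic convex domains, we have
\begin{equation}\label{equiv}
\varphi_{Fx}=F\circ\varphi_x.
\end{equation}
Define a holomorphic function $f_x$ on $\DD$ and a number $b(x)$ by
\begin{equation}\label{fx}
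f_x(\zeta)=\frac{\alpha(\varphi_x(\zeta)-z)}{\|x\|}=\zeta+b(x)\zeta^2+\cdots.
\end{equation}
It follows from \eqref{equiv} that
\begin{equation}\label{bF}
b(Fx)=\frac{\alpha\left(F'(z)^{-1}(F\circ\varphi_x)''(0)\right)}{2\|x\|}.
\end{equation}
Thus $b$ is unchanged by affine maps, but in general it depends on the convex realisation of the domain.

The domain $D$ is the union of an increasing sequence $(D^j)$ of bounded strongly convex domains with $C^\infty$ boundary. We fix such a sequence and mark the objects attached to $D^j$ by the index $j$.

\begin{lem}\label{approx}
For each covector $x$ of $D$, the lengths $\|x\|_j$ increase to $\|x\|$. If $x$ is regular in $D$ and $\varphi^j$ is an extremal disc for $x$ in $D^j$, then $\varphi^j\to\varphi_x$ locally uniformly. Moreover, $\vol_j(E)\to\vol(E)$ for each relatively compact Borel set $E$ in $D$.
\end{lem}

\begin{proof}
Clearly $\|x\|_j\le\|x\|_{j+1}\le\|x\|$. If $\varphi$ is extremal for $x$ in $D$ and $0<s<1$, then $\varphi(s\,\cdot)$ maps $\DD$ into $D^j$ for large $j$, and then $\|x\|_j\ge s\|x\|$. This proves the first assertion. It follows that every subsequential limit of $(\varphi^j)$ is extremal for $x$ in $D$, and so equals $\varphi_x$ when $x$ is regular. The last assertion follows from the first by dominated convergence, since the covectors of length exactly $1$ form a null set.
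\end{proof}

\section{Strongly convex domains}

In this section, $D$ is a bounded strongly convex domain with $C^\infty$ boundary. We use the following results of Lempert \cite{le} (see also \cite[Chapter 2.6]{ab}).
\begin{enumerate}
\item[(L1)] The Kobayashi--Royden metric is $C^\infty$ on $D\times(V\setminus\{0\})$.
\item[(L2)] For $z\in D$ and $u\in\partial I_z$, there is a unique holomorphic map $\varphi:\DD\to D$ with $\varphi(0)=z$ and $\varphi'(0)=u$. It is isometric for the Kobayashi distances and metrics, and extends smoothly to $\overline\DD$.
\item[(L3)] Each such $\varphi$ has a \emph{dual map} $\tp:\overline\DD\to V^*$, which is continuous, is holomorphic on $\DD$, and satisfies $\tp(\eta)(\varphi'(\eta))=1$ on $\overline\DD$ and
\[
\re\left[\overline\eta\,\tp(\eta)(\varphi(\eta)-w)\right]>0\qquad(|\eta|=1,\ w\in D).
\]
For $\eta\in\DD$, the functional $\tp(\eta)$ is the derivative at $\varphi(\eta)$ of a holomorphic left inverse $D\to\DD$ of $\varphi$.
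\end{enumerate}
By the last statement and the Schwarz--Pick lemma, $(\varphi(\eta),\tp(\eta))$ has length $1-|\eta|^2$. By (L1), it is the only covector of this length which takes the value $1$ on $\varphi'(\eta)$.

\begin{lem}\label{liouville}
Every covector of $D$ is regular. For $0<r<1$, the map
\[
R(x)=\left(\varphi_x(r),\,-\frac{\|x\|}{1-r^2}\,\tp_x(r)\right)
\]
is a bijection of $X$ which preserves $m$, and
\begin{equation}\label{reverse}
\varphi_{R(x)}(\zeta)=\varphi_x\left(\frac{r-\zeta}{1-r\zeta}\right).
\end{equation}
\end{lem}

\begin{proof}
We first check that $I_z$ is strongly convex. Since $D$ is strongly convex, there is $c>0$ such that $\frac12(y_0+y_1)+c|y_0-y_1|^2w\in\overline D$ whenever $y_0,y_1\in\overline D$ and $|w|\le1$. Let $u_0,u_1\in\partial I_z$, with discs $\varphi_0,\varphi_1$ as in (L2). Choose $\ell\in V^*$ of Euclidean norm $1$ with $\ell(u_0-u_1)=|u_0-u_1|$, and put $h(\zeta)=\ell(\varphi_0(\zeta)-\varphi_1(\zeta))/\zeta$. For $|w|\le1$, the map
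\[
\zeta\mapsto\tfrac12(\varphi_0(\zeta)+\varphi_1(\zeta))+c\,\zeta h(\zeta)^2w
\]
sends $\partial\DD$ into $\overline D$ and $0$ to $z$, and hence sends $\DD$ into $D$. Therefore
\[
\tfrac12(u_0+u_1)+c|u_0-u_1|^2w\in I_z\qquad(|w|\le1).
\]
It follows that the smooth hypersurface $\partial I_z$ has positive definite second fundamental form. So every covector is regular, and the Kobayashi--Royden metric is a smooth strongly convex Finsler metric.

Identify $\alpha\in V^*$ with the real covector $\re\alpha$, so that $m$ is a constant multiple of the symplectic volume. The Hamiltonian flow of the function $x\mapsto\|x\|$ is the geodesic flow: it moves $x$ along the unit speed geodesic with initial velocity $u(x)$, to the covector of the same length which takes the value $\|x\|$ on the velocity of that geodesic. By (L2), the geodesic is $t\mapsto\varphi_x(\tanh t)$, $t\in\RR$, and at time $t=\tanh^{-1}r$ its velocity is $(1-r^2)\varphi_x'(r)$. Hence $R$ is the time $t$ map of the flow followed by $(z,\alpha)\mapsto(z,-\alpha)$. By Liouville's theorem, it is a measure preserving bijection of $X$.

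Finally, the right-hand side of \eqref{reverse} has derivative $-(1-r^2)\varphi_x'(r)$ at $0$, and is therefore extremal for $R(x)$.
\end{proof}

For $n=1$, the next lemma is the Marx--Strohh\"acker inequality for convex univalent functions, and the inequality $\re p\ge0$ in its proof is due to Sheil-Small \cite{ss} and Suffridge \cite{su}.

\begin{lem}\label{coefficient}
For each covector $x$, there is a holomorphic function $\beta:\DD\to\overline\DD$ such that $f_x(\zeta)=\zeta/(1-\zeta\beta(\zeta))$. In particular, $|b(x)|=|\beta(0)|\le1$.
\end{lem}

\begin{proof}
Write $x=(z,\alpha)$ and $\varphi=\varphi_x$, so that $\tp(0)=\alpha/\|x\|$. The function
\[
q(\zeta,\eta)=\tp(\eta)\left(\frac{\varphi(\eta)-\varphi(\zeta)}{\eta-\zeta}\right)
\]
is continuous on $\overline\DD\times\overline\DD$ and holomorphic on $\DD\times\DD$, with $q(\eta,\eta)=1$ and $q(\zeta,0)=f_x(\zeta)/\zeta$. By (L3),
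\begin{equation}\label{pos}
\re\left[(1-\zeta\overline\eta)\,q(\zeta,\eta)\right]>0\qquad(\zeta\in\DD,\ |\eta|=1).
\end{equation}
For fixed $\zeta\in\DD$, the function $\eta\mapsto q(\zeta,\eta)/(1-\overline\zeta\eta)$ therefore has positive real part on $\partial\DD$, and hence on $\overline\DD$. So $q$ has no zero in $\DD\times\overline\DD$, and
\[
p(\zeta,\eta)=1+\frac{2\eta}{\eta-\zeta}\left(\frac1{q(\zeta,\eta)}-1\right)
\]
is holomorphic on $\DD\times\DD$ and continuous on $\DD\times\overline\DD$.

Fix $\eta$ with $|\eta|=1$ and substitute $\zeta=\eta(\tau-1)/(\tau+1)$, where $\tau\in\HH$. Then $1-\zeta\overline\eta=2/(\tau+1)$ and
\[
p(\zeta,\eta)=f(\tau)-\tau,\qquad\text{where}\quad f(\tau)=\frac{\tau+1}{q(\zeta,\eta)}.
\]
By \eqref{pos}, $f$ maps $\HH$ into $\HH$, and $f(t)/t\to1/q(\eta,\eta)=1$ as $t\to+\infty$. Hence \eqref{jw} gives $\re p(\zeta,\eta)\ge0$. By the minimum principle in $\eta$, this inequality holds on all of $\DD\times\DD$.

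Since $p(\zeta,0)=1$, Carath\'eodory's coefficient inequality shows that
\[
\beta(\zeta):=\frac12\,\frac{\partial p}{\partial\eta}(\zeta,0)=\frac1\zeta-\frac1{f_x(\zeta)}
\]
has modulus at most $1$, as required.
\end{proof}

\begin{lem}\label{exact}
For each Borel set $E\subset D$ and $0<r<1$, we have
\[
\int_{\{x\in X:\,\varphi_x(r)\in E\}}(1-\re b(x))\,dm(x)=(1-r)\vol(E).
\]
\end{lem}

\begin{proof}
For $x=(z,\alpha)$, we have $\varphi_{R(x)}(r)=z$ by \eqref{reverse}. By Lemma \ref{liouville}, the integral equals
\begin{equation}\label{pulled}
\int_{\{x=(z,\alpha)\in X:\,z\in E\}}\left(1-\re b(R(x))\right)dm(x).
\end{equation}
Differentiating \eqref{reverse} twice gives
\[
\varphi_{R(x)}''(0)=(1-r^2)^2\varphi_x''(r)-2r(1-r^2)\varphi_x'(r).
\]
Hence, in terms of the holomorphic function $h_x(\zeta)=\tp_x(\zeta)(\varphi_x''(\zeta))$, we have
\[
b(R(x))=r-\tfrac12(1-r^2)\,h_x(r).
\]
The rotated covector $x_\theta=(z,e^{-i\theta}\alpha)$ has extremal disc $\varphi_x(e^{i\theta}\zeta)$, with dual map $e^{-i\theta}\tp_x(e^{i\theta}\zeta)$. Thus $h_{x_\theta}(r)=e^{i\theta}h_x(re^{i\theta})$, which has mean value zero in $\theta$, and so
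\[
\frac1{2\pi}\int_0^{2\pi}b(R(x_\theta))\,d\theta=r.
\]
The rotations preserve both $m$ and the domain of integration in \eqref{pulled}, and the integrand is non-negative by Lemma \ref{coefficient}. Averaging \eqref{pulled} over $\theta$ completes the proof.
\end{proof}

\section{Horoballs along extremal discs}\label{along}

We return to an arbitrary hyperbolic convex domain $D$. The last two lemmas involve no constants depending on the domain, and this allows us to pass to the limit along the exhaustion $(D^j)$. For a regular covector $x$, let
\[
\psi_x(\tau)=\varphi_x\left(\frac{\tau-1}{\tau+1}\right)\qquad(\tau\in\HH).
\]

\begin{thm}\label{equality}
Let $x=(z,\alpha)$ be a regular covector of $D$ and let $u=u(x)$. Then $|b(x)|\le1$. If $b(x)=1$, then
\[
\psi_x(\tau)=z+\frac{\tau-1}2\,u,\qquad S(\psi_x,\lambda)=\overline D+\frac\lambda2\,u,\qquad D+itu=D
\]
for all $\tau\in\HH$, $\lambda>0$ and $t\in\RR$.
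\end{thm}

\begin{proof}
By Lemma \ref{approx}, Lemma \ref{coefficient} and Montel's theorem, we have $f_x(\zeta)=\zeta/(1-\zeta\beta(\zeta))$ for some holomorphic $\beta:\DD\to\overline\DD$. Hence $|b(x)|=|\beta(0)|\le1$.

Let $b(x)=1$. Then $\beta\equiv1$ by the maximum principle, which means that
\[
\alpha(\psi_x(\tau)-z)=\frac{\tau-1}2\,\|x\|.
\]
Hence the vector $v$ associated with $\psi_x$ in Theorem \ref{horo} satisfies $\alpha(2v)=\|x\|$. By Theorem \ref{horo}(iii), the map $\zeta\mapsto z+2\zeta v/(1-\zeta)$ sends $\DD$ into $D$, and it is therefore an extremal disc for $x$. By Lemma \ref{unique}, it equals $\varphi_x$. Thus $u=2v$ and $\psi_x$ is the affine map in Theorem \ref{horo}(iii). The remaining assertions are parts (iv) and (i) of that theorem.
\end{proof}

From now on, integrals over subsets of $X$ are taken over their regular covectors.

\begin{thm}\label{mean}
For each Borel set $E\subset D$ and $0<r<1$, we have
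\[
\int_{\{x\in X:\,\varphi_x(r)\in E\}}(1-\re b(x))\,dm(x)\le(1-r)\vol(E).
\]
\end{thm}

\begin{proof}
Suppose first that $E$ is open and relatively compact in $D$. Let $x\in X$ be regular, with $\varphi_x(r)\in E$. By Lemma \ref{approx}, we have $x\in X^j$ and $\varphi^j_x(r)\in E$ for all large $j$, and also $b_j(x)\to b(x)$. Since $1-\re b_j\ge0$, Fatou's lemma and Lemma \ref{exact} bound the integral by
\[
\liminf_j\,(1-r)\vol_j(E)=(1-r)\vol(E).
\]
Both sides of the asserted inequality are positive measures in $E$. It therefore extends to all open sets by monotone convergence, and then to all Borel sets by outer regularity of $\vol$.
\end{proof}

Next we use Frankel's rescaling to turn values of $b$ close to $1$, along one orbit of $\Aut D$, into the value $1$ in another convex realisation.

\begin{lem}\label{rescale}
Let $x=(z,\alpha)$ be a regular covector of $D$ such that
\begin{equation}\label{sup}
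\sup\{\re b(gx):g\in\Aut D\}=1.
\end{equation}
Then there is a biholomorphic map $F$ from $D$ onto a hyperbolic convex domain such that $b(Fx)=1$. Moreover, there is a one-parameter subgroup $(g_t)$ of $\Aut D$ with
\[
\left.\frac{d}{dt}\right|_{t=0}g_t(z)=iu(x)\qquad\text{and}\qquad\kappa(z,g_t(z))\le\sinh^{-1}|t|\quad(t\in\RR).
\]
\end{lem}

\begin{proof}
Since $|b|\le1$, there are $\gamma_k\in\Aut D$ with $b(\gamma_kx)\to1$. Let $A_k$ be the affine map given by Lemma \ref{normal} at the point $\gamma_k(z)$, and put $F_k=A_k\circ\gamma_k$. Then $F_k(z)=0$, the domain $F_k(D)$ is convex, and
\[
\{w:|w|<c_n\}\subset F_k(D)\subset\Pi.
\]
By the second inclusion, a subsequence, still denoted by $(F_k)$, converges locally uniformly to a holomorphic map $F:D\to\Pi$. By the first, $F_k'(z)^{-1}w\in I_z$ for $|w|\le c_n$, so the operators $F_k'(z)^{-1}$ are uniformly bounded. Hence $F'(z)$ is invertible, and $F$ is injective by Hurwitz's theorem.

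To see that $F(D)$ is convex, let $y,y'\in D$ and $0<s<1$. Take a closed Kobayashi ball $B$ in $D$, centred at $z$, which contains $y$ and $y'$. Then $F_k(B)$ is a Kobayashi ball of the convex domain $F_k(D)$, and so is convex. Hence $(1-s)F_k(y)+sF_k(y')=F_k(y_k)$ for some $y_k\in B$. By compactness of $B$, we obtain $(1-s)F(y)+sF(y')\in F(B)$. Being contained in $\Pi$, the convex domain $F(D)$ is hyperbolic.

The covector $Fx$ is regular. By \eqref{bF} and the affine invariance of $b$,
\[
b(Fx)=\lim_kb(F_kx)=\lim_kb(\gamma_kx)=1.
\]
Let $u'=u(Fx)=F'(z)u(x)$. By Theorem \ref{equality}, the formula $g_t(w)=F^{-1}(F(w)+itu')$ defines a one-parameter subgroup of $\Aut D$, and $g_t(z)=\psi_x(1+2it)$. The derivative at $t=0$ is $iu(x)$, and
\[
\kappa(z,g_t(z))\le\kappa_\HH(1,1+2it)=\sinh^{-1}|t|.\qedhere
\]
\end{proof}

\section{Quotients of convex domains}

We first derive a criterion for symmetry. It relies on the following theorem of Hano \cite{ha}, which extends earlier work of Borel and Koszul: \emph{a bounded domain in $\CC^n$ on which a connected unimodular Lie group of automorphisms acts transitively is symmetric}.

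\begin{lem}\label{criterion}
If \eqref{sup} holds for almost every $x\in X$, then $D$ is symmetric.
\end{lem}

\begin{proof}
By Fubini's theorem, there are a point $z\in D$ and a dense subset $W$ of the ball $\{\alpha\in V^*:\|(z,\alpha)\|<1\}$ such that $(z,\alpha)$ is regular and satisfies \eqref{sup} for each $\alpha\in W$.

The vectors $u(z,\alpha)$, $\alpha\in W$, span $V$ over $\RR$. Otherwise they would all be annihilated by $\re\alpha_0$ for some $\alpha_0$ with $0<\|(z,\alpha_0)\|<1$, whereas
\[
\re\alpha_0(u(z,\alpha))\ge\|(z,\alpha)\|-\|(z,\alpha-\alpha_0)\|>0
\]
for $\alpha\in W$ close to $\alpha_0$. Hence the vectors $iu(z,\alpha)$ also span $V$ over $\RR$.

Let $G$ be the identity component of $\Aut D$ and $K$ the stabiliser of $z$ in $G$, which is compact. By Lemma \ref{rescale}, the orbit $Gz$ is open. It is also closed since the action is proper, and so $G$ is transitive. Further, the Lie algebra of $G$ is spanned by that of $K$ and the generators of the groups $(g_t)$ which Lemma \ref{rescale} associates with the covectors $(z,\alpha)$, $\alpha\in W$.

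It remains to show that the homomorphism $\mu(g)=\log|\det\Ad g|$ vanishes on $G$. It vanishes on $K$ by compactness. Let $C$ be the maximum of $|\mu|$ on the compact set $U=\{g\in G:\kappa(z,g(z))\le1\}$. Since $\kappa$ is a length metric and $G$ is transitive, each $g\in G$ is a product of at most $\kappa(z,g(z))+2$ elements of $U$. For each of the groups $(g_t)$ above, it follows that
\[
|t|\,|\mu(g_1)|=|\mu(g_t)|\le C(\sinh^{-1}|t|+2)\qquad(t\in\RR),
\]
which forces $\mu(g_t)=0$ for all $t$. Hence $G$ is unimodular, and Hano's theorem applies.
\end{proof}

Let $\Gamma$ be a discrete subgroup of $\Aut D$. It is countable and acts properly discontinuously, so there is a Borel set $\mathcal F\subset D$ which meets each orbit exactly once. The volume of $\Gamma\backslash D$ is $\vol(\mathcal F)$. Fix $o\in D$ and let $B(t)$ be the open Kobayashi ball in $D$ with centre $o$ and radius $t$. The volume of the corresponding ball in $\Gamma\backslash D$ is
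\[
v_\Gamma(t)=\vol\left(\mathcal F\cap\Gamma B(t)\right).
\]
Neither quantity depends on the choice of $\mathcal F$.

\begin{thm}\label{main}
Let $D\subset\CC^n$ be a convex domain containing no complex affine line, and let $\Gamma$ be a discrete subgroup of $\Aut D$. If
\[
\liminf_{t\to\infty}e^{-2t}v_\Gamma(t)=0,
\]
then $D$ is biholomorphic to a bounded symmetric domain.
\end{thm}

\begin{proof}
For a regular covector $x$, let
\[
\delta(x)=\inf_{\gamma\in\Gamma}\,(1-\re b(\gamma x))\ge0.
\]
By Lemma \ref{criterion}, it suffices to show that $\delta=0$ almost everywhere on $X$.

Fix $\rho>0$ and let $Z$ be the set of regular covectors $(z,\alpha)\in X$ with $z\in B(\rho)$. The number $N$ of elements $\gamma\in\Gamma$ with $\gamma B(\rho)\cap B(\rho)\ne\emptyset$ is finite, and each covector belongs to $\gamma Z$ for at most $N$ elements $\gamma$. For $t>0$, put
\[
r=\tanh t,\qquad E=\mathcal F\cap\Gamma B(t+\rho),\qquad Y=\{y\in X \text{ regular}:\varphi_y(r)\in E\}.
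\]
If $x\in Z$, then $\varphi_x(r)\in B(t+\rho)$, and so $\gamma(\varphi_x(r))\in E$ for some $\gamma\in\Gamma$. By \eqref{equiv}, this means $\gamma x\in Y$. Using the invariance of $m$ and then Theorem \ref{mean}, we obtain
\begin{align*}
\int_Z\delta\,dm&\le\sum_{\gamma\in\Gamma}\int_Z\mathbf 1_Y(\gamma x)\,(1-\re b(\gamma x))\,dm(x)\\
&=\sum_{\gamma\in\Gamma}\int_{Y\cap\gamma Z}(1-\re b)\,dm\\
&\le N\int_Y(1-\re b)\,dm\\
&\le N(1-\tanh t)\vol(E)\ \le\ 2Ne^{-2t}\,v_\Gamma(t+\rho).
\end{align*}
The left-hand side does not depend on $t$, while the right-hand side has lower limit $0$ as $t\to\infty$. Hence $\delta=0$ almost everywhere on $Z$. Since $\rho$ is arbitrary, the proof is complete.
\end{proof}

\begin{cor}\label{finite}
Let $D\subset\CC^n$ be a convex domain containing no complex affine line, for instance a bounded convex domain. Then $D$ is symmetric if and only if $\Gamma\backslash D$ has finite volume for some discrete subgroup $\Gamma$ of $\Aut D$. Here the volume may be any of the Bergman, K\"ahler--Einstein and Kobayashi--Eisenman volumes.
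\end{cor}

\begin{proof}
If the volume is finite, then $v_\Gamma$ is bounded by Remark \ref{volumes}, and Theorem \ref{main} applies. The converse follows from Borel's theorem \cite{bo}.
\end{proof}

\begin{cor}\label{qp}
If the universal cover of a quasi-projective manifold $M$ is biholomorphic to a hyperbolic convex domain $D$, then $D$ is symmetric.
\end{cor}

\begin{proof}
By resolution of singularities, $M$ is the complement of a normal crossing divisor in a compact manifold $\overline M$. Cover $\overline M$ by finitely many coordinate polydiscs $\DD^n$, each meeting $M$ in a set of the form $(\DD\setminus\{0\})^k\times\DD^{n-k}$, in such a way that the concentric polydiscs of radius $1/2$ still cover $\overline M$.

The Kobayashi--Royden metric of $M$ lifts to that of $D$, and on each of the above sets it is bounded by the Kobayashi--Royden metric of that set. Hence the volume of $M$ is dominated there by a multiple of the product of the Poincar\'e area forms. This product has finite integral over the smaller polydisc. So $M$ has finite volume and Theorem \ref{main} applies.
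\end{proof}

\begin{rem}
Discreteness cannot simply be omitted: the non-symmetric homogeneous Siegel domains of Piatetski-Shapiro are hyperbolic and convex, and their quotient by the full automorphism group is a point. We do not know whether the rate $e^{2t}$ in Theorem \ref{main} is optimal for $n\ge2$.
\end{rem}

\begin{exam}
Let $T$ be the Teichm\"uller space of surfaces of genus $g$ with $p$ punctures, where $3g-3+p\ge2$. It is the universal cover of a quasi-projective manifold, namely a moduli space of curves with level structure. It is not symmetric, since $\Aut T$ is discrete by the theorems of Royden \cite{ro} and of Earle and Kra \cite{ek}. By Corollary \ref{qp}, $T$ is not biholomorphic to a convex domain. For closed surfaces, Markovic \cite{ma} deduced this from his stronger theorem that the Carath\'eodory and Kobayashi metrics of $T$ differ. Since $T$ can be realised as a bounded contractible pseudoconvex domain, these properties cannot replace convexity in Corollary \ref{finite}.
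\end{exam}

\begin{exam}
We end by viewing condition \eqref{sup} in the setting of \cite{cr}. Let $D$ be the open unit ball of a finite dimensional JB*-triple and let $x=(0,\alpha)$ be regular. Then $I_0=\overline D$, and $e=u(x)$ is an extreme point of $\overline D$, that is, a maximal tripotent. We have $\varphi_x(\zeta)=\zeta e$ and $b(x)=0$. For $0<r<1$, the M\"obius transformation $g_{-re}$ induced by $-re$ satisfies
\[
g_{-re}(\zeta e)=\frac{\zeta-r}{1-r\zeta}\,e=-re+(1-r^2)(\zeta+r\zeta^2+\cdots)\,e,
\]
and hence $b(g_{-re}x)=r$. Letting $r\to1$ and using homogeneity, we see that \eqref{sup} holds for every regular covector of $D$. The horoballs at $e$ are affine images of $D$, described in \cite{cr} by means of Bergmann operators. In the realisation given by Lemma \ref{rescale}, they become the translates in Theorem \ref{equality}.
\end{exam}

\end{document}
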